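\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\acts}{\curvearrowright}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\hG}{\widehat{G}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title{W$^*$-superrigidity for Poisson point processes on products of locally compact groups}
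\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove W$^*$-superrigidity theorems in which neither acting group is required to be discrete. Let $G$ be a product of two or more groups such as $\PSL_2(\RR)$, $\PSL_2(\mathbb{Q}_p)$ or the automorphism group of a regular tree. We show that the crossed product von Neumann algebra of the Poisson point process on $G$ determines the group and the action among all free probability measure preserving actions of all locally compact second countable groups, up to induction and compact kernels. For products of rank one Lie groups we treat every free irreducible action.
\end{abstract}

\section*{Introduction}

A free probability measure preserving (pmp) action $G \acts X$ of a locally compact second countable (lcsc) group gives rise to a von Neumann algebra $L^\infty(X) \rtimes G$. The action is \emph{W$^*$-superrigid} if both $G$ and $X$ can be recovered from this algebra. The point of the notion is that nothing is assumed about a competing free pmp action $H \acts Y$ with the same algebra.

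For countable groups the first examples are due to Peterson \cite{Pe} and to Popa and Vaes \cite{PV10}. Ioana \cite{Io} proved that Bernoulli shifts of icc Kazhdan groups are W$^*$-superrigid, and Ioana, Popa and Vaes \cite{IPV} did the same for icc products of nonamenable groups. In all of these results $H$ is countable as well.

The nondiscrete theory was begun by Brothier, Deprez and Vaes \cite{BDV}. They proved that many crossed products by lcsc groups have a unique Cartan subalgebra, and deduced a \emph{strong rigidity} theorem, in which both groups are assumed to be products and both actions are assumed to be irreducible. This leaves the problem of whether a nondiscrete group can have a W$^*$-superrigid action. To our knowledge no example has appeared. We show that the Poisson point process, which is the nondiscrete counterpart of the Bernoulli shift, is one.

Two operations never change a crossed product up to stable isomorphism: extending the acting group by a compact kernel, and inducing to a larger group. We call the result of these an \emph{inflation} (Definition \ref{inflation}). Superrigidity among lcsc groups can only mean that there are no other competitors.

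\begin{thm}\label{poissonthm}
Let $G = G_1 \times \cdots \times G_n$ with $n \geq 2$, where each $G_i$ is a unimodular, nonamenable and weakly amenable lcsc group with property (S). Assume that $G$ has no nontrivial compact normal subgroup. Let $G \acts X$ be the Poisson point process on $G$, or more generally any free Poisson factor.

Then for any lcsc group $H$ and any free pmp action $H \acts Y$, the following are equivalent:
\begin{enumerate}
\item[(a)] $L^\infty(X) \rtimes G$ and $L^\infty(Y) \rtimes H$ are stably isomorphic,
\item[(b)] the two actions are stably orbit equivalent,
\item[(c)] $H \acts Y$ is an inflation of $G \acts X$.
\end{enumerate}
The equivalence of (b) and (c) holds without weak amenability.
\end{thm}

The theorem applies to $\PSL_2(\RR) \times \PSL_2(\RR)$, to $\PSL_2(\RR) \times \PSL_2(\mathbb{Q}_p)$ and to $\Aut(T_3) \times \Aut(T_3)$. It also applies to $F_2 \times F_2$, where it allows the competitors of a Bernoulli shift to be nondiscrete.

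For Bernoulli shifts and countable $H$, one passes from (b) to (c) by Popa's cocycle superrigidity theorem \cite{Po}. That theorem needs the target group to embed in the unitary group of a finite von Neumann algebra, which fails already for $H = \PSL_2(\RR)$. The orbit equivalence superrigidity theorem of Monod and Shalom \cite{MS} does not apply either: it concerns countable groups, and it assumes that $H \acts Y$ is mildly mixing. We replace both by a description of the couplings between $G$ and an arbitrary group. Write $\hG_i = \prod_{k \neq i} G_k$, and call an action of $G$ \emph{irreducible} if every $\hG_i$ acts ergodically.

\begin{thm}\label{modelthm}
Let $G = G_1 \times \cdots \times G_n$ with $n \geq 2$, where each $G_i$ is a unimodular nonamenable lcsc group with property (S). Let $(\Omega, m)$ be a coupling of $G$ with a unimodular lcsc group $H$, and assume that $G \acts H \bs \Omega$ is irreducible.

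Then there are complete separable metric spaces $M_i$ with continuous actions of $G_i \times H$, and a $G \times H$-equivariant Borel map
\[
\Psi = (\Psi_1, \ldots, \Psi_n) : \Omega \to M = M_1 \times \cdots \times M_n,
\]
with the following properties:
\begin{enumerate}
\item[(i)] $H$ acts on $M_i$ by isometries, all its orbits are dense, and closed balls of radius $1/8$ in $M_i$ are compact,
\item[(ii)] the orbit maps $G_i \to M_i$ are proper, and $(\Psi_i)_* m$ has full support,
\item[(iii)] $\Psi_* m$ is finite on compact sets, and the orbit map $H \to M$ at any point of its support is proper.
\end{enumerate}
\end{thm}

The example to keep in mind is $\Omega = M = G$, with $H$ an irreducible lattice in $G$. Theorem \ref{poissonthm} follows because the Poisson process is too random to map to a space like $H \bs M$, unless that space is a point. For Lie groups we can identify $M$ directly, and then no randomness is needed.

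\begin{thm}\label{liethm}
Let $G$ be a product of at least two connected centre-free simple Lie groups of real rank one, and let $G \acts X$ be a free irreducible pmp action. Let $H \acts Y$ be a free pmp action of an lcsc group whose crossed product is stably isomorphic to $L^\infty(X) \rtimes G$.

Then there are a closed cofinite subgroup $\Lambda \leq G$ and a pmp action $\Lambda \acts X_0$ such that $X \cong \Ind_\Lambda^G X_0$ and $H \acts Y$ is an inflation of $\Lambda \acts X_0$. If $H$ is connected and has no nontrivial compact normal subgroup, then $H \cong G$ and the two actions are conjugate.
\end{thm}

The operator algebraic input to Theorems \ref{poissonthm} and \ref{liethm} is the uniqueness theorem of \cite{BDV}, which we use as a black box. What is new here is the ergodic theory.

\subsection*{Structure of paper}

Section \ref{basics} collects definitions and the results that we quote. In Section \ref{model} we prove Theorem \ref{modelthm}. In Section \ref{superrigidity} we deduce Theorems \ref{poissonthm} and \ref{liethm}. The appendix explains how an isomorphism of cross-section equivalence relations produces a coupling.

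\tableofcontents

\section{Actions, cross-sections and couplings}\label{basics}

\subsection{Basic definitions}

All groups are lcsc, and $\lambda_G$ is a left Haar measure on $G$. Actions are Borel actions on standard Borel spaces, and ``free'' means essentially free. We discard invariant null sets without comment, and replace almost everywhere invariant sets and equivariant maps by strict ones, see \cite[Appendix B]{Zi}. Two actions are \emph{conjugate} if they are isomorphic along an isomorphism of the acting groups. Two von Neumann algebras are \emph{stably isomorphic} if they become isomorphic after tensoring with $B(\ell^2)$.

A closed subgroup $H_0 \leq H$ is \emph{cofinite} if $H/H_0$ carries an invariant probability measure. A pmp action $H_0 \acts Y_0$ then induces a pmp action of $H$ on $\Ind_{H_0}^H Y_0 = H \times_{H_0} Y_0$. Conversely, a pmp action of $H$ with an equivariant map to $H/H_0$ is induced from a pmp action of $H_0$ on the fibre over the trivial coset \cite{Zi78}.

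\begin{defn}\label{inflation}
A pmp action $H \acts Y$ is an \emph{inflation} of $G \acts X$ if there are a closed cofinite subgroup $H_0 \leq H$, a compact normal subgroup $K$ of $H_0$, and a pmp action $H_0 \acts Y_0$ such that $Y \cong \Ind_{H_0}^H Y_0$ and $H_0/K \acts K \bs Y_0$ is conjugate to $G \acts X$.
\end{defn}

\begin{defn}
The \emph{marked Poisson process} on $G$ is the Poisson point process on $G \times [0,1]$ with intensity $\lambda_G \otimes \mathrm{Leb}$, where $G$ acts by left translation. A \emph{Poisson factor} is a factor of this action, for some normalisation of $\lambda_G$.
\end{defn}

When $G$ is noncompact, Poisson factors are mixing. In particular, they are irreducible for the groups in Theorem \ref{poissonthm}. The unmarked Poisson point process on a nondiscrete noncompact group is a free Poisson factor, see \cite[Section 1.2]{Me}. On an infinite countable group, so is every nontrivial Bernoulli shift.

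\begin{defn}[\cite{BDV}]
Let $\mathcal{S}(G) \subset L^1(G)$ be the set of probability densities. The group $G$ has \emph{property (S)} if there is a continuous map $\eta : G \to \mathcal{S}(G)$ such that
\[
\lim_{k \to \infty} \| \eta(gkh) - g \cdot \eta(k) \|_1 = 0
\]
uniformly for $g, h$ in compact sets.
\end{defn}

\begin{example}
Connected simple Lie groups of rank one with finite centre are weakly amenable and have property (S). So do groups acting properly on trees or on hyperbolic graphs of bounded degree. See \cite{BDV} for these facts. We will not need the definition of weak amenability.
\end{example}

\subsection{Cross-sections and crossed products}

Let $G \acts (X, \mu)$ be a free pmp action. A \emph{cross-section} is a Borel set $T \subset X$ such that $GT$ is conull and the action map $U \times T \to X$ is injective for some identity neighbourhood $U$. We write $\Rel_T$ for the restriction of the orbit equivalence relation to $T$. It has countable classes.

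\begin{thm}[\cite{Fo,FHM}, see also \cite{KPV,BDV}]\label{crosssection}
Every free pmp action has a cross-section, and for each cross-section $T$:
\begin{enumerate}
\item There is a unique finite measure $\mu_T$ on $T$, the \emph{Palm measure}, such that $\mu$ restricted to $UT \cong U \times T$ is $\lambda_G \otimes \mu_T$. A Borel set $A \subset T$ is null if and only if $GA$ is null.
\item $\Rel_T$ is nonsingular, and it is ergodic exactly when the action is. Its Radon--Nikodym cocycle at $(gt, t)$ is $\Delta_G(g)$, for the appropriate sign convention for the modular function.
\item $L^\infty(X) \rtimes G$ is stably isomorphic to the von Neumann algebra $L(\Rel_T)$.
\end{enumerate}
\end{thm}

Two free pmp actions are \emph{stably orbit equivalent} if they have cross-sections whose nonsingular equivalence relations are isomorphic.

\begin{example}
For the Poisson point process, let $T$ consist of the configurations which meet a fixed relatively compact identity neighbourhood exactly in the identity. Then $\Rel_T$ is the restriction of the Palm equivalence relation of \cite{Me} to a set of positive measure. So Theorem \ref{poissonthm} says that the II$_1$ factor of the Palm equivalence relation remembers the group and the process.
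\end{example}

\begin{thm}[Brothier--Deprez--Vaes {\cite[Theorem A]{BDV}}]\label{cartan}
Let $G$ be a finite product of nonamenable, weakly amenable lcsc groups with property (S), and let $G \acts X$ be a free pmp action. Then $L^\infty(X) \rtimes G$ has a unique Cartan subalgebra up to unitary conjugacy.
\end{thm}

\begin{prop}\label{wstar}
Let $G \acts X$ be as in Theorem \ref{cartan}, with $G$ unimodular and the action ergodic. Let $H \acts Y$ be a free pmp action. Then the two crossed products are stably isomorphic if and only if the actions are stably orbit equivalent.
\end{prop}

\begin{proof}
One direction is Theorem \ref{crosssection}(3). For the other, choose cross-sections $T \subset X$ and $T' \subset Y$, so that
\[
L(\Rel_T) \mathbin{\overline{\otimes}} B(\ell^2) \cong L(\Rel_{T'}) \mathbin{\overline{\otimes}} B(\ell^2).
\]
This algebra is a factor, so $H \acts Y$ is ergodic. Uniqueness of the Cartan subalgebra passes to amplifications, so $L^\infty(T) \mathbin{\overline{\otimes}} \ell^\infty$ and $L^\infty(T') \mathbin{\overline{\otimes}} \ell^\infty$ are unitarily conjugate. A Cartan inclusion determines its equivalence relation \cite{FM}. Hence $\Rel_T$ and $\Rel_{T'}$ have isomorphic restrictions to sets of positive measure. By ergodicity these sets are again cross-sections.
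\end{proof}

\subsection{Couplings}

Say that an action of a unimodular group $A$ on a $\sigma$-finite measure space $(\Omega, m)$ is \emph{principal} if there is an equivariant Borel isomorphism $\Omega \cong A \times Z$ with $m = \lambda_A \otimes \zeta$, where $A$ acts by left translation. Two Borel trivialisations differ by a map $(a, z) \mapsto (a b(z), z)$. By unimodularity the \emph{quotient measure} $\zeta$ on $Z = A \bs \Omega$ is therefore canonical, and it is preserved by every automorphism of $(\Omega, m)$ commuting with $A$. We will use repeatedly that for a principal action
\begin{equation}\label{decay}
m(aE \cap E') \to 0 \text{ as } a \to \infty, \quad \text{whenever } m(E), m(E') < \infty.
\end{equation}

\begin{defn}
A \emph{coupling} of unimodular groups $G$ and $H$ is a nonzero measure space $(\Omega, m)$ with commuting principal actions of $G$ and $H$, both of whose quotient measures are finite.
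\end{defn}

After normalising the measures, a coupling gives pmp actions $G \acts H \bs \Omega$ and $H \acts G \bs \Omega$. The next statement is standard (compare \cite{BFS,KKR}), and we prove it in the appendix.

\begin{prop}\label{coupling}
Let $G \acts X$ and $H \acts Y$ be stably orbit equivalent free pmp actions, with $G$ unimodular and $X$ ergodic. Then $H$ is unimodular, and there is a coupling $\Omega$ of $G$ and $H$ with $H \bs \Omega \cong X$ and $G \bs \Omega \cong Y$.
\end{prop}

We will recognise inflations by the following criterion.

\begin{lem}\label{graph}
Let $\Omega$ be a coupling with quotients $(X, \mu) = H \bs \Omega$ and $(Y, \nu) = G \bs \Omega$, where $X$ is ergodic. Let $H_0 \leq H$ be closed, and let $\rho : H_0 \to G$ be a proper continuous homomorphism with kernel $K$, image $\Lambda$ and graph $S = \{(\rho(h), h) : h \in H_0\}$. Suppose that there is an equivariant Borel map $\Omega \to (G \times H)/S$.

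Then $H_0$ and $\Lambda$ are cofinite, and there is a pmp action $H_0 \acts Y_0$ such that
\[
Y \cong \Ind_{H_0}^H Y_0 \quad \text{and} \quad X \cong \Ind_\Lambda^G (K \bs Y_0).
\]
\end{lem}

\begin{proof}
Let $Y_0 \subset \Omega$ be the fibre over the trivial coset, on which $H_0$ acts through $S$. Dividing by $G$ gives an equivariant map $Y \to H/H_0$ with fibre $Y_0$. So $H_0$ is cofinite, and $\nu$ is induced from an invariant probability measure $\nu_0$ on $Y_0$.

Dividing by $H$ gives an equivariant map $X \to G/\Lambda$ with fibre $K \bs Y_0$. So $\Lambda$ is cofinite, and $X = G \times_\Lambda (K \bs Y_0)$ as a Borel $G$-space. Let $\mu'$ be the invariant probability measure on it induced from the image of $\nu_0$. We must show that $\mu' = \mu$.

Choose a Borel section $s : H/H_0 \to H$. The bijection
\[
G \times H/H_0 \times Y_0 \to \Omega, \qquad (g, t, y) \mapsto (g, s(t)) y
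\]
is a trivialisation for $G$, so in these coordinates $m$ is a multiple of the product measure. The projection to $X$ is $(g, t, y) \mapsto [g, Ky]$. It takes the class of $m$ to the class of $\mu$, and the class of the product measure to that of $\mu'$. Thus $\mu$ and $\mu'$ are equivalent, and they are equal because $\mu$ is ergodic.
\end{proof}

\section{The isometric model of a coupling}\label{model}

In this section $G$ is as in Theorem \ref{modelthm}. Since nothing is known about $H$, we compose $\Omega$ with its opposite to obtain a coupling of $G$ with itself. This device is due to Furman \cite{Fu}, and was extended to lcsc groups in \cite{BFS}. A self-coupling has to respect the product structure of $G$. This yields an $H$-invariant set in a product of two $H$-spaces, and we use the slices of that set to define a metric.

\subsection{Self-couplings of a product}

The result of this subsection is a locally compact form of the product rigidity of Monod--Shalom \cite{MS} and Sako \cite{Sa}. Property (S) is used here in the same way as in \cite{Sa} and \cite{BDV}.

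Let $G'$ be a second copy of $G$, and let $\Sigma$ be a coupling of $G$ and $G'$. An \emph{$(i,j)$-set} is a subset of $\Sigma$ which is invariant under $\hG_i \times \hG'_j$. It is \emph{right finite} if its image in $\hG'_j \bs \Sigma$ has finite measure, and \emph{left finite} if its image in $\hG_i \bs \Sigma$ has finite measure. Let $R_{ij}$ be the essential union of the right finite $(i,j)$-sets, and $L_{ij}$ that of the left finite ones. Both families of sets are preserved by $G \times G'$, so $R_{ij}$ and $L_{ij}$ are $G \times G'$-invariant.

\begin{lem}\label{cover}
For each $i$ the sets $R_{i1}, \ldots, R_{in}$ cover $\Sigma$. For each $j$ the sets $L_{1j}, \ldots, L_{nj}$ cover $\Sigma$.
\end{lem}

\begin{proof}
By symmetry it is enough to prove the first claim. Suppose that it fails. The complement of $\bigcup_j R_{ij}$ is again a coupling, so we may assume that every $R_{ij}$ is null. We will show that $G_i$ is amenable.

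Trivialise the action of $G'$ and invert the group coordinate. After rescaling the measure, $\Sigma = G \times Z$ for a pmp $G$-space $(Z, \zeta)$, and $G$ acts by
\[
g(u, z) = (\alpha(g, z) u, gz)
\]
for a cocycle $\alpha = (\alpha_1, \ldots, \alpha_n) : G \times Z \to G$.

Fix $j$. Since $R_{ij}$ is null, $\hG_i$ has no nonzero invariant vector in $L^2(\hG'_j \bs \Sigma) = L^2(G_j \times Z)$. So the closed convex hull of every $\hG_i$-orbit contains $0$. For a compact set $C \subset G_j$, a compact identity neighbourhood $V \subset G_j$ and $a \in \hG_i$ we have
\[
\langle a \cdot 1_{V \times Z}, 1_{CV \times Z} \rangle \geq \lambda_{G_j}(V) \, \zeta\{ z : \alpha_j(a, z) \in C \}.
\]
The left side has infimum zero over $a$. Hence there is a sequence $a_k \in \hG_i$ with $\alpha_j(a_k, \cdot) \to \infty$ in measure. Let $\eta_j$ witness property (S) for $G_j$, and put
\[
\xi_k^j(z) = \eta_j\big( \alpha_j(a_k, z)^{-1} \big).
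\]
Any $g \in G_i$ commutes with $a_k$, so the cocycle identity gives
\[
\alpha_j(a_k, gz)^{-1} = \alpha_j(g, z) \, \alpha_j(a_k, z)^{-1} \, \alpha_j(g, a_k z)^{-1}.
\]
The laws of the two outer factors do not depend on $k$, and the middle factor tends to infinity in measure. Therefore
\[
\int_Z \| \xi_k^j(gz) - \alpha_j(g, z) \cdot \xi_k^j(z) \|_1 \, d\zeta(z) \to 0 \quad \text{for every } g \in G_i.
\]

Do this for every $j$, and set $\xi_k(u, z) = \prod_j \xi_k^j(z)(u_j)$. These are probability densities on $\Sigma$ with $\| g \xi_k - \xi_k \|_1 \to 0$ for all $g \in G_i$. Since the action of $G$ is principal too, there is a nonsingular $G_i$-equivariant map $\Sigma \to G_i$. Pushing forward gives asymptotically invariant probability densities on $G_i$, which contradicts nonamenability.
\end{proof}

\begin{lem}\label{match}
If $k \neq i$, then $R_{ij} \cap L_{kj}$ is null.
\end{lem}

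\begin{proof}
Otherwise there are a right finite $(i,j)$-set $E$ and a left finite $(k,j)$-set $E'$ whose intersection is not null. The action of $G_k$ on $\hG_k \bs \Sigma$ is principal, and $G_k$ is noncompact. By \eqref{decay} we can choose $g_1, g_2, \ldots \in G_k$ such that $g_r E' \cap g_s E'$ has measure at most $2^{-r-s}$ in $\hG_k \bs \Sigma$ whenever $r \neq s$. By Borel--Cantelli, almost every point of $\Sigma$ lies in only finitely many of the sets $g_r E'$.

Now work in $\hG'_j \bs \Sigma$, where $E$ has finite measure. By dominated convergence, the measure of $E \cap g_r E'$ tends to zero. But $G_k \leq \hG_i$ preserves $E$, so $E \cap g_r E' = g_r(E \cap E')$ has constant positive measure.
\end{proof}

\begin{prop}\label{bifinite}
For each $i$ there are an index $j$ and a non-null $(i,j)$-set which is both left and right finite.
\end{prop}

\begin{proof}
By Lemma \ref{cover} we can choose $j$ with $R_{ij}$ not null, and then $k$ with $R_{ij} \cap L_{kj}$ not null. By Lemma \ref{match}, $k = i$. So some right finite $(i,j)$-set meets some left finite one in a non-null set.
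\end{proof}

\subsection{Construction of the metric spaces}

An invariant set in a product of two actions classically gives rise to an isometric factor; see \cite{GW} for the nonsingular setting. Here the two finiteness conditions will make that factor locally compact.

\begin{proof}[Proof of Theorem \ref{modelthm}]
Let $X = H \bs \Omega$ and $Y = G \bs \Omega$. Let $(W_i, m_i)$ be the quotient $\hG_i \bs \Omega \cong G_i \times Y$. The group $G_i \times H$ acts on it preserving $m_i$, and the action of $G_i$ is principal. An $H$-invariant function on $W_i$ is the same thing as a $\hG_i$-invariant function on $X$. So irreducibility says that $H$ is ergodic on every $W_i$.

\medskip\noindent\emph{Step 1: a map to a Hilbert space.}
Let $\Sigma = H \bs (\Omega \times \Omega)$ for the diagonal action, with its quotient measure. Trivialising the action of $H$ on either factor identifies $\Sigma$ with $X \times \Omega$ and with $\Omega \times X$. Hence $\Sigma$ is a coupling of $G$, acting on the first factor, with $G'$, acting on the second.

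Fix $i$ and apply Proposition \ref{bifinite}. The set that it provides corresponds to a non-null $H$-invariant set $E \subset W_i \times W_j$. Write $E_w \subset W_j$ and $E^v \subset W_i$ for its slices. By ergodicity there are constants $r, c > 0$ such that $m_j(E_w) = r$ and $m_i(E^v) = c$ almost everywhere. Since $\hG'_j \bs \Sigma \cong X \times W_j$, right finiteness says that $r < \infty$. In the same way, left finiteness says that $c < \infty$.

Put $f(w) = r^{-1/2} 1_{E_w}$. On an $H$-invariant conull subset of $W_i$, this is an $H$-equivariant map to the unit sphere of $L^2(W_j)$. For $w_0$ in that subset, Fubini's theorem gives $\int \langle f(w), f(w_0) \rangle \, dm_i(w) = c$. The integrand is nonnegative, and it is at least $1/2$ when $\| f(w) - f(w_0) \| \leq 1$. Therefore
\begin{equation}\label{smallball}
m_i \{ w : \| f(w) - f(w_0) \| \leq 1 \} \leq 2c.
\end{equation}

\medskip\noindent\emph{Step 2: the space $M_i$.}
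Choose a probability measure $p$ on $G_i$ equivalent to Haar measure. Let $\mathcal{F}$ be the space of classes of measurable maps from $G_i$ to the unit sphere of $L^2(W_j)$, with the complete separable metric
\[
d(F, F') = \int_{G_i} \| F(u) - F'(u) \| \, dp(u).
\]
The group $H$ acts isometrically on $\mathcal{F}$ through the values, and $G_i$ acts by $(gF)(u) = F(ug)$. These actions commute. They are continuous, since $d$ induces convergence in measure. Define
\[
\Psi_i : W_i \to \mathcal{F}, \qquad \Psi_i(w)(u) = f(uw).
\]
This map is $G_i \times H$-equivariant. Let $\tau = (\Psi_i)_* m_i$, and let $M_i$ be the support of $\tau$. We also regard $\Psi_i$ as a map $\Omega \to M_i$.

If $d(\Psi_i(w), \Psi_i(w_0)) \leq 1/2$, then $\| f(uw) - f(uw_0) \| \leq 1$ for a set of $u$ of $p$-measure at least $1/2$. By \eqref{smallball} and Fubini, the set of such $w$ has measure at most $4c$. So every closed ball of radius $1/4$ has $\tau$-measure at most $4c$.

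\medskip\noindent\emph{Step 3: proof of (i).}
By ergodicity, every continuous $H$-invariant function on $M_i$ is constant. Applying this to the distance from an orbit shows that all $H$-orbits are dense.

Fix $o \in M_i$ and $0 < \e < 1/16$, and let $v = \tau(B(o, \e)) > 0$. Every open ball of radius $2\e$ in $M_i$ contains an $H$-translate of $B(o, \e)$, so it has measure at least $v$. Hence a $4\e$-separated subset of a closed ball of radius $1/8$ has at most $4c/v$ points. Such a ball is therefore totally bounded, and so it is compact. In particular, the closed $1/16$-neighbourhood of a compact set is compact.

\medskip\noindent\emph{Step 4: proof of (ii).}
For $g \in G_i$ the function $o \mapsto d(go, o)$ is continuous and $H$-invariant. It is thus a constant, which we denote by $|g|$. Let $U_i = \{ g : |g| \leq 1/8 \}$. Every $g \in U_i$ maps $B(o, 1/8)$ into $B(o, 1/4)$, and the preimages of these balls in $W_i$ have finite positive measure. By \eqref{decay}, the closed set $U_i$ is compact.

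Suppose that $go$ and $g'o$ lie in a set $B$ of diameter at most $1/8$. Then $|g' g^{-1}| = d(g'o, go) \leq 1/8$. So
\begin{equation}\label{return}
\{ g \in G_i : go \in B \} \text{ is contained in a right translate of } U_i.
\end{equation}
This shows that the orbit maps are proper. Full support holds by the definition of $M_i$.

\medskip\noindent\emph{Step 5: proof of (iii).}
Give $M$ the maximum metric. In the coordinates $\Omega \cong G \times Y$ we have $\Psi(g, y) = g \Psi(e, y)$. By \eqref{return}, the preimage of a Borel set of diameter at most $1/8$ meets each $G \times \{y\}$ in a set of measure at most $\prod_i \lambda_{G_i}(U_i)$. Since $Y$ has finite measure, $\Psi_* m$ is finite on compact sets.

Let $o$ lie in the support of $\Psi_* m$, let $C \subset M$ be compact, and let $C'$ be its closed $1/16$-neighbourhood. If $ho \in C$, then $h$ maps $\Psi^{-1}(B(o, 1/16))$ into $\Psi^{-1}(C')$. The first of these sets has positive measure, and both have finite measure. By \eqref{decay} for the action of $H$ on $\Omega$, all such $h$ lie in a compact set.
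\end{proof}

\section{Superrigidity}\label{superrigidity}

\subsection{Poisson factors}

In this subsection we prove Theorem \ref{poissonthm}. Here is the idea. Observe an $H$-invariant function on $M$ along an $N \times N$ grid in $G_1 \times G_2$. The two groups move different coordinates of $M$, so only $e^{O(N)}$ outcomes can be told apart. A nonconstant function of the Poisson process, observed along a sparse grid, needs $e^{cN^2}$ outcomes. These are versions of two familiar facts: smooth $\mathbb{Z}^2$-actions have zero entropy, and factors of Bernoulli shifts are uniformly mixing (see \cite{RW}). We give a direct argument.

\begin{prop}\label{transitive}
In the setting of Theorem \ref{modelthm}, suppose that $X = H \bs \Omega$ is a Poisson factor. Then the support of $\Psi_* m$ is a single $H$-orbit.
\end{prop}

\begin{proof}
Fix $o_*$ in the support, and let $\varphi(o) = \min\{1, d(o, H o_*)\}$. This function is $H$-invariant and $1$-Lipschitz, so $\varphi \circ \Psi$ descends to a function $u : X \to [0,1]$. It is enough to show that $u$ is essentially constant. Indeed, $\varphi$ is then constant on the support, where it takes the value $0$, and the orbit $H o_*$ is closed by Theorem \ref{modelthm}(iii).

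Suppose that $u$ is not essentially constant. Choose $0 < \e \leq 1/16$ such that $\EE |u - t| \geq 5\e$ for all $t \in \RR$. We regard $u$ as a function of the marked Poisson process $x$. Using a Borel section of $\Omega \to X$, we get an $M$-valued random variable $o_x$ such that
\[
u(gx) = \varphi(g o_x) \quad \text{for all } g \in G.
\]
Choose a compact set $C = C_1 \times \cdots \times C_n \subset M$ which contains $o_x$ with probability at least $3/4$. Choose also a compact set $Q \subset G$ and a $[0,1]$-valued function $u'$, depending only on the restriction of $x$ to $Q \times [0,1]$, such that $\EE |u - u'| \leq \e$.

\medskip\noindent\emph{The grid.}
The group $G_1$ is nonamenable, so it is not a directed union of compact subgroups. Hence there is a compact symmetric identity neighbourhood $V_1 \subset G_1$ which contains the projection of $QQ^{-1}$ and generates a noncompact subgroup. Word length with respect to $V_1$ is unbounded on that subgroup. Taking every second vertex of a long geodesic, we get for each $N$ elements $a_1 = e, a_2, \ldots, a_N \in G_1$ with
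\[
a_{k+1} a_k^{-1} \in V_1^2, \qquad a_k a_{k'}^{-1} \notin V_1 \text{ for } k \neq k'.
\]
Choose $V_2$ and $b_1, \ldots, b_N \in G_2$ in the same way. Consider the random $N \times N$ arrays
\[
A = \big( u(a_k b_l x) \big)_{k,l}, \qquad A' = \big( u'(a_k b_l x) \big)_{k,l}.
\]
The sets $(a_k b_l)^{-1} Q$ are pairwise disjoint, so the entries of $A'$ are independent. For arrays we write $\| \cdot \|$ for the average absolute value of the entries.

\medskip\noindent\emph{The array $A$ has few outcomes.}
Fix $o_1 \in M_1$. The compact set $V_1^2 \, \overline{B}(o_1, 2\e)$ can be covered by some number $D_1$ of sets of diameter at most $\e$. By density of orbits, any set $P \subset M_1$ of diameter at most $\e$ lies in an $H$-translate of $\overline{B}(o_1, 2\e)$. Since $H$ acts isometrically and commutes with $G_1$, it follows that for every $g \in V_1^2$ the set $gP$ is covered by $D_1$ sets of diameter at most $\e$.

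By induction on $N$, we can partition $C_1$ into $O(D_1^N)$ pieces $P$ such that each of $a_1 P, \ldots, a_N P$ has diameter at most $\e$. Do the same for $C_2$ and the $b_l$, and partition the remaining $C_i$ into finitely many sets of diameter at most $\e$. Taking products, we partition $C$ into at most $D^N$ pieces, with $D$ independent of $N$, such that each function $o \mapsto \varphi(a_k b_l o)$ varies by at most $\e$ on each piece.

So there is a set $\mathcal{T}$ of at most $D^N$ arrays with entries in $[0,1]$ such that, with probability at least $3/4$, we have $\| A - t \| \leq \e$ for some $t \in \mathcal{T}$. By Markov's inequality, $\| A - A' \| \leq 2\e$ with probability at least $1/2$. Therefore
\[
\mathbb{P}\big[ \| A' - t \| \leq 3\e \text{ for some } t \in \mathcal{T} \big] \geq 1/4.
\]

\medskip\noindent\emph{The array $A'$ has many outcomes.}
For fixed $t \in \mathcal{T}$, the quantity $\| A' - t \|$ is an average of $N^2$ independent $[0,1]$-valued random variables, each of mean at least $4\e$. By Hoeffding's inequality, the probability above is at most $D^N \exp(-2\e^2 N^2)$. This is a contradiction for large $N$.
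\end{proof}

\begin{proof}[Proof of Theorem \ref{poissonthm}]
Proposition \ref{wstar} gives the equivalence of (a) and (b). This is the only use of weak amenability.

Assume (b). Let $\Omega$ be the coupling of Proposition \ref{coupling}. Since $X$ is mixing, it is irreducible, and Theorem \ref{modelthm} applies. By Proposition \ref{transitive}, $H$ is transitive on the support $O$ of $\Psi_* m$. Fix $o \in O$, and let $S$ be its stabiliser in $G \times H$, so that $O \cong (G \times H)/S$.

The orbit maps of $G$ and of $H$ at $o$ are proper, so both projections $S \to G$ and $S \to H$ are proper. The first is onto, because $H$ is transitive on $O$. The kernel of the second is the stabiliser of $o$ in $G$, which is compact. It fixes every point of $O = Ho$, so it is the kernel of $G \acts O$. It is thus a compact normal subgroup of $G$, and hence trivial.

Therefore $S$ is the graph of a proper continuous surjection $\rho : H_0 \to G$, where $H_0 \leq H$ is closed. Lemma \ref{graph}, with $\Lambda = G$, gives (c).

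Assume (c), and identify $X$ with $K \bs Y_0$. Lift a cross-section $T \subset X$ to a set $T' \subset Y_0 \subset Y$ by a Borel section. An element of $H$ which takes one point of $T'$ to another lies in $H_0$, and its image in $G$ does the same to the corresponding points of $T$. By freeness, $T'$ is a cross-section for $H \acts Y$, and $\Rel_{T'} \cong \Rel_T$. The isomorphism preserves null sets by Theorem \ref{crosssection}(1). This gives (b).
\end{proof}

\begin{remark}
Mixing alone would not be enough in Theorem \ref{poissonthm}. Let $L = \PSL_2(\RR) \times \PSL_2(\RR)$, let $G \cong F_2 \times F_2$ be a reducible lattice in $L$, and let $H$ be an irreducible one. The action $G \acts L/H$ is free and mixing, and it is stably orbit equivalent to $H \acts L/G$. The latter is not an inflation of the former, because no finite index subgroup of $H$ maps onto $F_2 \times F_2$.
\end{remark}

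\subsection{Products of rank one Lie groups}

We use two classical results. By the Gleason--Yamabe theorem \cite{MZ}, an lcsc group $L$ with $L/L^\circ$ compact has a compact normal subgroup whose quotient is a Lie group. By Furstenberg's lemma \cite{Fst}, if a connected noncompact simple Lie group acts linearly on a finite dimensional real vector space, then every invariant probability measure on the projective space is supported on fixed points.

\begin{lem}\label{lie}
In the setting of Theorem \ref{modelthm}, suppose that $G_i$ is a connected centre-free simple Lie group. Then there is a continuous equivariant map from $M_i$ to a $G_i \times H$-space $A_i$ which, as a $G_i$-space, is a disjoint union of finitely many copies of $G_i$.
\end{lem}

\begin{proof}
Partition $M_i$ into \emph{blocks}, two points being in the same block if they are joined by a chain with steps of length at most $1/16$. Blocks are open. The connected group $G_i$ preserves each block, and $H$ permutes them transitively. Their preimages therefore partition $Y = G \bs \Omega$ into sets of equal positive measure, so there are finitely many blocks. Fix a block $B$, with stabiliser $H_B \leq H$. It suffices to construct the map on $B$, equivariantly for $G_i \times H_B$, and then induce from $H_B$ to $H$.

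\medskip\noindent\emph{The block is homogeneous.}
The set of points that can be reached from a compact set in a given number of steps is compact. By the Arzel\`a--Ascoli theorem, $\Isom(B)$ is lcsc and acts properly on $B$. Let $L$ be the closure of the image of $H_B$ in it. The orbits of $L$ are closed and dense, so $B = L/K$ with $K$ compact.

The action of $G_i$ commutes with $L$, so it is given by a continuous homomorphism $G_i \to N_L(K)/K$. This homomorphism is proper by Theorem \ref{modelthm}(ii), and hence injective. Thus there is a closed subgroup $P \leq L$, containing $K$ as a normal subgroup, with $P/K \cong G_i$ and $G_i \bs B = L/P$. The part of $Y$ lying over $B$ maps equivariantly to $L/P$. So $L/P$ carries a nonzero finite measure which is invariant under $H_B$, and therefore under $L$.

\medskip\noindent\emph{Reduction to a Lie group.}
Since $P/K$ is connected, $P$ and $K$ have the same image in $L/L^\circ$. This image is compact and cofinite, so $L/L^\circ$ is compact. Choose a compact normal subgroup $C$ with $L/C$ a Lie group. The group $P \cap KC$ is compact and normal in $P$, so it equals $K$, and hence $PC/KC \cong G_i$. Replacing $B$ by $C \bs B$, we may assume that $L$ is a Lie group.

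By Levi's theorem, the Lie algebra $\mathfrak{p}$ of $P$ contains a subalgebra $\fs$ which maps isomorphically onto $\mathfrak{p}/\mathfrak{k}$, the Lie algebra of $G_i$. A noncompact simple Lie algebra acts trivially on a compact Lie group, so $\mathfrak{p} = \mathfrak{k} \oplus \fs$ as Lie algebras. Then $\fs$ is the only noncompact simple ideal of $\mathfrak{p}$. So $P$ normalises $\fs$, and $P \to \Aut(\fs)$ has kernel $K$ and image $\Inn(\fs)$.

\medskip\noindent\emph{The subalgebra $\fs$ is normalised by $L$.}
The map $lP \mapsto \Ad(l)\fs$ pushes the invariant measure on $L/P$ to an invariant finite measure on a Grassmannian. Its support contains every conjugate of $\fs$. By Furstenberg's lemma, $\fs$ normalises all its conjugates. So any two conjugates normalise each other, and being simple, they are equal or they commute. Hence there are only finitely many, and $N = N_L(\fs)$ is open.

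Let $D$ be the kernel of $N \to \Aut(\fs)$. The subgroup $DP$ is the preimage of $\Inn(\fs)$, so it is open. Then $D/K \cong DP/P$ carries a nonzero finite invariant measure, and so $D$ is compact. A conjugate of $\fs$ other than $\fs$ would lie in the Lie algebra of $D$, which is impossible. Thus $N = L$.

Now $D$ is a compact normal subgroup of $L$ containing $K$, and $L/D$ lies between $\Inn(\fs)$ and $\Aut(\fs)$. On $D \bs B = L/D$ the group $G_i \cong \Inn(\fs)$ acts by right translation, freely and with finitely many orbits. The map $B \to D \bs B$ is the one we want.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liethm}]
Propositions \ref{wstar} and \ref{coupling} give a coupling $\Omega$ with quotients $X$ and $Y$. Theorem \ref{modelthm} and Lemma \ref{lie} give an equivariant map $\Phi : \Omega \to A_1 \times \cdots \times A_n$, whose target is a disjoint union of finitely many copies of $G$. By ergodicity, $\Phi$ takes values in a single $G \times H$-orbit $O$.

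Fix $o \in O$. The stabiliser $H_0$ of $Go$ is an open subgroup of finite index in $H$. The stabiliser of $o$ in $G \times H$ is the graph of a continuous homomorphism $\rho : H_0 \to G$.

Since $\Omega \cong G \times Y$, the measure $\Phi_* m$ restricts to a Haar measure on $Go \cong G$. If $\rho(h)$ stays in a compact set, then $h$ maps a fixed compact neighbourhood of $o$ into a fixed compact set. By \eqref{decay}, $h$ then stays in a compact set. So $\rho$ is proper. Lemma \ref{graph} now gives the first assertion, with $\Lambda = \rho(H_0)$ and $X_0 = (\ker \rho) \bs Y_0$.

If $H$ is connected and has no nontrivial compact normal subgroup, then $H_0 = H$ and $\rho$ is injective. The cofinite subgroup $\Lambda$ is connected, so it is normal by the Borel density theorem \cite{Fst}. The quotient $G/\Lambda$ is then a compact group, so it is trivial. Hence $\rho$ is an isomorphism and $X \cong Y_0 \cong Y$.
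\end{proof}

\begin{remark}
Our argument needs at least two factors, and it needs the competing action to preserve a probability measure. It says nothing about simple groups.
\end{remark}

\begin{question}
Does Theorem \ref{poissonthm} hold for the Poisson point process on $\mathrm{SL}_3(\RR)$? Does it hold on an arbitrary product of two nonamenable unimodular groups without compact normal subgroups?
\end{question}

\appendix
\section{From cross-sections to couplings}

\begin{proof}[Proof of Proposition \ref{coupling}]
Let $T \subset (X, \mu)$ and $T' \subset (Y, \nu)$ be cross-sections, with identity neighbourhoods $U \subset G$ and $U' \subset H$. Let $\theta : T \to T'$ be a nonsingular isomorphism of their equivalence relations. After discarding null sets, the actions are free, the cross-sections meet every orbit, and $\theta$ is a Borel isomorphism.

Since $G$ is unimodular, $\theta_* \mu_T$ is $\Rel_{T'}$-invariant. Let $f$ be the density of $\nu_{T'}$ with respect to it. By Theorem \ref{crosssection}(2), we have $f(ht) = \Delta_H(h) f(t)$ whenever $t, ht \in T'$, outside an invariant null set. The same formula extends $f$ to a positive function on $Y$ with $f(hy) = \Delta_H(h) f(y)$. The law of $\log f$ is a probability measure on $\RR$ which is invariant under translation by $\log \Delta_H(H)$. So $H$ is unimodular. By ergodicity $f$ is constant, and we rescale $\lambda_H$ so that $\theta_* \mu_T = \nu_{T'}$.

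Define
\[
\Omega = \{ (gt, h\theta(t)) : g \in G,\ h \in H,\ t \in T \} \subset X \times Y,
\]
with $G$ and $H$ acting on their own coordinates. Choose a Borel map $q : X \to T$ with $q(x) \in Gx$, and with $q(gt) = t$ for $g \in U$ and $t \in T$. Then $(h, x) \mapsto (x, h\theta(q(x)))$ is an $H$-equivariant Borel bijection $H \times X \to \Omega$. Let $m$ be the image of $\lambda_H \otimes \mu$. In these coordinates $G$ acts on $X$ in the given way, and on each fibre $H$ by a right translation. So $m$ is $G \times H$-invariant. Symmetrically, we get a $G$-equivariant bijection $G \times Y \to \Omega$, and an invariant measure $m'$ corresponding to $\lambda_G \otimes \nu$.

The map $(g, h, t) \mapsto (gt, h\theta(t))$ is injective on $U \times U' \times T$. On its image, both $m$ and $m'$ equal $\lambda_G \otimes \lambda_H \otimes \mu_T$. Countably many translates of this image cover $\Omega$, so $m = m'$. Thus $(\Omega, m)$ is a coupling with quotients $X$ and $Y$.
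\end{proof}

\end{document}
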